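\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Derived equivalence of symmetric algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Db}{\operatorname{D^b}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
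\newtheorem{rmk}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
We show that over every field there is a finite-dimensional symmetric algebra which no algorithm can recognise up to derived equivalence, or up to stable equivalence of Morita type. There is also an algebra of finite global dimension which cannot be recognised up to derived equivalence. Our algebras are built from tuples of automorphisms of a rational variety. Tilting changes these tuples by braid moves, and we recover their monodromy group from a graded stable Grothendieck group.

\emph{Keywords:} symmetric algebra, derived equivalence, stable equivalence, tilting mutation, graded algebra, word problem

\emph{2020 Mathematics Subject Classification:} 16E35, 16D50, 16W50, 20F10
\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem in representation theory is to decide when two finite-dimensional algebras have equivalent derived categories. By Rickard's theorem \cite{ricmor} this happens exactly when one is the endomorphism algebra of a tilting complex over the other, but the theorem does not say where to look for such a complex. Many ways of producing tilting complexes are known. Over a symmetric algebra one can mutate indefinitely \cite{ai}, and Grant \cite{grant} showed that periodicity of an endomorphism algebra makes a sequence of mutations return to the algebra where it began. In the other direction there is a long list of computable derived invariants. Constructions and invariants together have solved the problem for representation-finite self-injective algebras \cite{asa}, for gentle algebras \cite{aps}, and for Brauer graph algebras \cite{oz}.

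In this article we show that the problem has no general solution, even for symmetric algebras over a finite field, and even if one of the two algebras is fixed. All algebras handed to an algorithm are given by structure constants in the prime field.

\begin{thma}
Let $k$ be a field and $G$ a finitely presented group. There is an algorithm which constructs, from a word $w$ in the generators of $G$, a finite-dimensional $k$-algebra $A_w$ of finite global dimension, with trivial extension $B_w$, such that the following are equivalent:
\begin{enumerate}
\item $w=1$ in $G$;
\item $A_w$ and $A_1$ are derived equivalent;
\item the symmetric algebras $B_w$ and $B_1$ are derived equivalent;
\item $B_w$ and $B_1$ are stably equivalent of Morita type.
\end{enumerate}
In particular, if $G$ has unsolvable word problem then none of these conditions is decidable.
\end{thma}

This will be proved in Subsection \ref{pfa}. As far as we know, these decision problems had not been settled over any field. It follows that no computable list of derived invariants is complete, and that over a finite field there is no computable bound on the size of the two-sided tilting complex needed to realise an equivalence. We make no claim about stable equivalences which are not of Morita type.

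The algebras come from the following construction. We take a rational fourfold $X$ with an action of a product $\Gamma$ of two free groups. To a tuple $g=(g_1,\ldots,g_n)\in\Gamma^n$, with $n\geq3$, we associate an algebra $A(g)$, by gluing $n$ copies of $\Db(X)$, and its trivial extension $B(g)$. The \emph{monodromy group} $H(g)\leq\Gamma$ is generated by the elements $g_jg_i^{-1}$, and a \emph{braid move} replaces two adjacent entries $(x,y)$ of $g$ by $(y,yx^{-1}y)$.

\begin{thmb}
Tuples related by braid moves give derived equivalent algebras. On the other hand, suppose that $k$ is algebraically closed and that $H(g)$ and $H(g')$ have no nontrivial nilpotent normal subgroups, where $g,g'\in\Gamma^n$. If $B(g)$ and $B(g')$ are stably equivalent of Morita type, then $H(g)\cong H(g')$.
\end{thmb}

This combines Theorems \ref{braid} and \ref{monodromy}. We do not classify the tilting complexes over our algebras. Instead we show that gradings by free groups can be carried across an equivalence, and we read off $H(g)$ from the graded Cartan matrix.

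The plan of the proof is that of Markov's theorem on $4$-manifolds \cite{markov}: after adding some redundancy, all presentations of the trivial group give equivalent objects, while an invariant detects nontrivial groups. The group theory we need is due to Adian, Rabin, Mihailova and Miller \cite{mih,miller}, and Liberman and Teicher \cite{lt} used Mihailova's subgroups to show that Hurwitz equivalence is undecidable. Our braid moves are a version with coefficients of the action of mapping classes on derived categories of gentle algebras \cite{hkk}. The transport of $\Z$-gradings is due to Rouquier \cite{rou}, and we pass to free groups by iterating abelian covers, as Weist did for quiver representations \cite{weist}.

Here is an outline. \S2 fixes notation and recalls what we need about equivalences, gradings and groups. In \S3 we construct the variety and the algebras, and show that braid moves give derived equivalences. \S4 explains how to transport gradings, and \S5 recovers the monodromy group. In \S6 we prove Theorem A and give two consequences.

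\section{Background}

Algebras are finite-dimensional over a field $k$, modules are finitely generated right modules, and equivalences are $k$-linear. We write $D=\Hom_k(-,k)$.

\subsection{Derived and stable equivalences}\label{equivs}

The \emph{trivial extension} of $A$ is the symmetric algebra $A\oplus DA$, in which $DA$ is an ideal of square zero. Derived equivalent algebras have derived equivalent trivial extensions \cite{ricstab}, and derived equivalent self-injective algebras are stably equivalent of Morita type \cite{rictwo}. A stable equivalence of Morita type is induced by an exact functor which preserves projective modules. Both kinds of equivalence survive extension of the base field.

We will use Keller's form of tilting theory \cite{kel}. Suppose that the perfect derived category of a dg category is generated, as a thick subcategory, by an object $T$ with $\Hom(T,T[j])=0$ for $j\neq0$. Then it is equivalent to the perfect derived category of $\End(T)$.

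\subsection{Gradings}

Let $B=\bigoplus_{\gamma\in\pi}B_\gamma$ be graded by a group $\pi$. A map $M\to M'$ of graded modules has degree $\gamma$ if it sends each $M_\eta$ into $M'_{\gamma\eta}$. This makes $\Hom_B(M,M')$ and $\Ext^j_B(M,M')$ into graded spaces. The \emph{shift} $\gamma M$ is defined by $(\gamma M)_{\gamma\eta}=M_\eta$. A graded module is projective as a graded module if and only if it is projective.

Suppose that $1=\sum e_p$ is a sum of orthogonal idempotents of trivial degree, and choose elements $c_p\in\pi$. We can \emph{regrade} $B$ by moving the degree $\gamma$ part of $e_qBe_p$ to degree $c_q\gamma c_p^{-1}$. Up to equivalence, this changes neither the category of graded modules nor its shifts.

Now let $B$ be self-injective. Graded modules, with maps of trivial degree, have a triangulated stable category. Its rational Grothendieck group $N(B)$ is the cokernel of the graded Cartan map, and the shifts make it a left $\Q\pi$-module. A \emph{graded stable equivalence} is a triangle equivalence of these categories which commutes with each shift up to isomorphism, so it preserves $N(B)$.

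We call the grading \emph{connected} if the graded stable category is not a product of two nonzero triangulated categories. If $B$ is not semisimple and the grading is connected, then the degrees which occur in $B$ generate $\pi$. Indeed, graded modules decompose according to the cosets of the subgroup that these degrees generate.

\subsection{Groups}

Recall that a free group has a total order invariant under left and right multiplication, that each of its nontrivial subgroups maps onto $\Z$, and that a surjective endomorphism of a free group of finite rank is an automorphism. We need the Adian--Rabin theorem in the following explicit form.

\begin{thm}[{\cite[Lemma 3.6]{miller}}]\label{rabin}
Let $G$ be finitely presented with generators $x_1,\ldots,x_q$, and let $w$ be a word in them. Define $G_w$ by adding generators $a,b,c$ and relations
\begin{gather*}
a^{-1}ba=c^{-1}b^{-1}cbc,\qquad a^{-2}b^{-1}aba^2=c^{-2}b^{-1}cbc^2,\\
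a^{-3}[w,b]a^3=c^{-3}bc^3,\qquad a^{-3-i}x_iba^{3+i}=c^{-3-i}bc^{3+i}\quad(1\leq i\leq q).
\end{gather*}
Then $G_w$ is trivial if and only if $w=1$ in $G$.
\end{thm}

Let $F$ be the free group on the generators of $G_w$. Following Mihailova \cite{mih}, let $H_w\leq F\times F$ be generated by the pairs $(x,x)$, for $x$ a generator, and $(r,1)$, for $r$ a relator. Then $H_w$ consists of all pairs $(u,v)$ with $u=v$ in $G_w$. The length of this list of generators does not depend on $w$. Nor does its image in the abelianisation of $F\times F$, because $w$ only occurs inside a commutator.

\begin{lem}\label{mih}
$H_w$ has no nontrivial nilpotent normal subgroup. If $w=1$ in $G$ then $H_w=F\times F$, and otherwise $H_w$ is not isomorphic to $F\times F$.
\end{lem}
\begin{proof}
Both projections $H_w\to F$ are onto, which gives the first statement. Let $K$ be the kernel of $F\to G_w$. An element $(u,v)$ with $u\neq1\neq v$ has abelian centraliser, so the elements of $H_w$ with nonabelian centraliser lie in $K\times K$. If $G_w\neq1$ this is a proper subgroup of $H_w$. But $F\times F$ is generated by its elements with nonabelian centraliser.
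\end{proof}

\section{Constructing algebras}

We describe a rational variety with a tilting bundle and many automorphisms, and glue copies of its derived category along these automorphisms.

\subsection{A rational surface}\label{surface}

Fix an integer $m\geq2$, an element $\lambda\in k$ with $\lambda^{m+2}=1$, and a set $J\subset k^\times$ of size $m$ which is disjoint from $\lambda J$. If the characteristic is not $2$ or $3$ we can take $m=2$, $\lambda=-1$ and $J=\{1,2\}$. In any characteristic such data exist over a finite extension of the prime field. Until \S6 we assume that $k$ contains them.

Let $Y$ be the closure of $\{x_1x_2x_3=1\}$ in $(\BP^1)^3$, which is the blow-up of $\BP^2$ at the three coordinate points. Reading indices modulo $3$, its boundary consists of the curves
$$C_i^+=\{x_{i+1}=0,\ x_{i+2}=\infty\},\qquad C_i^-=\{x_{i+1}=\infty,\ x_{i+2}=0\},$$
each with coordinate $x_i$. Let $Z$ be the blow-up of $Y$ at the points with coordinate in $J$ on each $C_i^+$, and with coordinate in $\lambda J$ on each $C_i^-$. In $\Pic Z$, let $h_i$ be the class of a fibre of $x_i$, let $\epsilon_i$ be the sum of the $2m$ exceptional curves over $C_i^\pm$, and put $r_i=mh_i-\epsilon_i$. The classes $r_i$ are linearly independent and $r_i\cdot K_Z=0$. Write $W$ for their span over $\Q$.

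The following involutions are in the spirit of those studied by Blanc \cite{blanc}.

\begin{lem}\label{auts}
The group $\Z/2*\Z/2*\Z/2$ acts on $Z$. It preserves $W$ and acts faithfully on it.
\end{lem}
\begin{proof}
Let $f(x)=\lambda^{-1}\prod_{s\in J}(x-s)/(x-\lambda s)$, so that $f(0)=\lambda$ and $f(\infty)=\lambda^{-1}$. Define a birational involution of $Y$ by
$$\iota_1(x_1,x_2,x_3)=(x_1,\ f(x_1)x_3,\ x_2/f(x_1)).$$
It is regular where $x_1\notin J\cup\lambda J$. It maps $C_2^+$ to $C_3^-$ and $C_3^+$ to $C_2^-$, multiplying the coordinate by $\lambda$, so it permutes the chosen points on these four curves. Near the fibre $x_1=s\in J$ it sends $x_2$ to a unit times $(x_1-s)/x_2$. So it becomes regular after blowing up the point $x_1=s$ of $C_1^+$, and swaps the two components of the new fibre. The same holds at $x_1=\lambda s$, using $1/x_2$ and $C_1^-$. Hence $\iota_1$ is an automorphism of $Z$. Define $\iota_2$ and $\iota_3$ by cyclic symmetry.

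The involution $\iota_1$ fixes $h_1$, swaps $\epsilon_2$ and $\epsilon_3$, and sends $\epsilon_1$ to $2mh_1-\epsilon_1$. It sends $h_2$ to the class $h_3+mh_1-\epsilon_1$ of a fibre of $f(x_1)x_3$, and similarly $h_3$ to $h_2+mh_1-\epsilon_1$. So in the basis $r_1,r_2,r_3$ it acts by
$$(\alpha_1,\alpha_2,\alpha_3)\mapsto(m(\alpha_2+\alpha_3)-\alpha_1,\ \alpha_3,\ \alpha_2).$$
Suppose that a vector has positive entries and that its $i$th entry is not strictly the largest. As $m\geq2$, its image under $\iota_i$ has positive entries, of which the $i$th is strictly the largest. Therefore no nonempty reduced word in the $\iota_i$ fixes $(1,1,1)$.
\end{proof}

This group contains free groups of every finite rank. Fix such a subgroup $F$ of rank at least $2$, and let $\Gamma=F\times F$ act on $X=Z\times Z$. As $F$ has trivial centre, $\Gamma$ acts faithfully on $W\otimes W$. For $\gamma\in\Gamma$ and a sheaf $L$ on $X$ we write $\gamma L=\gamma_*L$.

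\begin{lem}\label{tilt}
$X$ has a full strong exceptional collection of line bundles. If $T$ is their direct sum, then $R=\End(T)$ is connected and $\HH^1(R)=0$.
\end{lem}
\begin{proof}
The surface $Y$ has a full strong exceptional collection $\CO,L_1,\ldots,L_5$, where the $L_j$ are the pullbacks of $\CO(1)$ along its three maps to $\BP^1$ and its two contractions to $\BP^2$ \cite{bss}. As in \cite{hp}, pull this back to $Z$ and insert after $\CO$ the bundles $\CO(E)$, for $E$ an exceptional curve of $Z\to Y$. The derived direct images of $\CO(E)$, $\CO(-E)$ and $\CO(E'-E)$, for $E'\neq E$, are $\CO_Y$, $I$ and $I$, where $I$ is the ideal of a point. As each $L_j$ is globally generated, it follows that the new collection is exceptional and strong. It is full by Orlov's blow-up formula \cite{orlov}. External products give the collection on $X$. Each of its members receives a nonzero map from $\CO_X$, so $R$ is connected.

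We have $\HH^1(R)=\HH^1(X)$, which embeds in the space of vector fields on $X$ because $H^1(\CO_X)=0$. So it is enough to consider vector fields on $Z$. These are the vector fields on $Y$ which vanish at the chosen points. Every vector field on $Y$ comes from the torus, and so multiplies each $x_i$ by a constant. Vanishing at a chosen point of $C_i^+$ forces this constant to be zero.
\end{proof}

\subsection{Construction of the algebras}\label{constr}

Let $n\geq3$ and $g\in\Gamma^n$, and fix an ample line bundle $\CO(1)$ on $X$. We say that bundles $T_i=T(d_i)$, for $1\leq i\leq n$, are \emph{admissible} for $g$ if
$$\Hom(\gamma L,L')\neq0\quad\textrm{and}\quad\Ext^{>0}(\gamma L,L')=0$$
whenever $i<j$, $\gamma\in\{1,g_jg_i^{-1}\}$, and $L$ and $L'$ are indecomposable summands of $T_i$ and $T_j$. By Serre's theorems, this holds when $d_1\ll d_2\ll\ldots\ll d_n$.

\begin{defn}
Given admissible bundles, let $A(g)=\bigoplus_{i\leq j}A_{ji}$, where $A_{ii}=\End(T_i)\cong R$ and, for $i<j$,
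$$A_{ji}=A^a_{ji}\oplus A^b_{ji},\qquad A^a_{ji}=\Hom(T_i,T_j),\qquad A^b_{ji}=\Hom(g_i^{-1}T_i,g_j^{-1}T_j).$$
The product of an element of type $a$ and an element of type $b$, in either order, is zero. All other products are given by composition. Let $B(g)$ be the trivial extension of $A(g)$.
\end{defn}

The algebra $A=A(g)$ is basic. Its \emph{vertices} are the pairs $p=(i,L)$ with $L$ a summand of $T_i$, and we call $i$ the \emph{level} of $p$. Order them by level and then by position in the exceptional collection. Then $e_pAe_p=k$, and $e_qAe_p=0$ for $q<p$. In particular $A$ has finite global dimension.

The spaces $A^a_{ji}$ and $A^b_{ji}$ are the derived Hom spaces between tilting objects of $\Db(X)$, so they are two-sided tilting complexes over $A_{jj}$ and $A_{ii}$. We note two consequences. First, they are indecomposable bimodules, as $R$ is connected. Secondly, $A^a_{lj}A^a_{ji}=A^a_{li}$ and $A^b_{lj}A^b_{ji}=A^b_{li}$ for $i<j<l$, as composition induces an isomorphism from the derived tensor product.

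\subsection{Braid moves}

Let $\Lambda$ be the algebra obtained by replacing $X$ with a point. It has indecomposable projective modules $P_1,\ldots,P_n$. For $i<j$ the space $\Hom(P_i,P_j)$ has a basis $a,b$, and these maps compose by the rules $aa=a$, $bb=b$ and $ab=ba=0$. Write $\Lambda(g)$ for $\Lambda$ with the $\Gamma$-grading in which $a$ has trivial degree and $b:P_i\to P_j$ has degree $g_jg_i^{-1}$.

\begin{lem}\label{mut}
Let $g'$ be obtained from $g$ by a braid move in positions $i$ and $i+1$. There are complexes $U_1,\ldots,U_n$ of graded projective $\Lambda(g)$-modules which generate the graded perfect complexes up to shift, and whose sum is a tilting complex with graded endomorphism algebra $\Lambda(g')$.
\end{lem}
\begin{proof}
Put $\delta=g_{i+1}g_i^{-1}$ and let $U$ be the complex
$$\delta P_i\xrightarrow{\ (a,b)\ }\delta P_{i+1}\oplus P_{i+1}$$
in degrees $-1$ and $0$. We take the sequence $P_1,\ldots,P_{i-1},P_{i+1},U,P_{i+2},\ldots,P_n$, which clearly generates.

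The complex $\Hom(U,P_{i+1})$ is an isomorphism $k^2\to k^2$. It follows that $U$ is exceptional, and there are no nonzero morphisms of any cohomological degree from a later member of the sequence to an earlier one. In the forward direction we have the following.
\begin{enumerate}
\item $\Hom(P_{i+1},U)$ has as basis the two inclusions $u_1,u_2$.
\item For $h<i$, the complex $\Hom(P_h,U)$ is an injection $k^2\to k^4$ with image spanned by $u_1a$ and $u_2b$. So its cohomology has basis $u_1b,u_2a$.
\item For $j>i+1$, the complex $\Hom(U,P_j)$ is a surjection $k^4\to k^2$ whose kernel has basis $(b,0),(0,a)$.
\end{enumerate}
All these classes lie in cohomological degree $0$. If we call $u_2$, $u_2a$ and $(0,a)$ the new maps of type $a$, and the others the new maps of type $b$, then they compose as in $\Lambda$. The maps of type $a$ have trivial degree. The map $u_1$ has degree $\delta$, and $(b,0)$ has degree $g_j(\delta g_{i+1})^{-1}$. As $g'_i=g_{i+1}$ and $g'_{i+1}=\delta g_{i+1}$, this is the grading of $\Lambda(g')$.
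\end{proof}

\begin{thm}\label{braid}
Up to derived equivalence, $A(g)$ and $B(g)$ are independent of the choice of admissible bundles, and are unchanged by braid moves.
\end{thm}
\begin{proof}
We model $\Db(X)$ by bounded below complexes of injective sheaves, on which $\Gamma$ acts strictly by direct image. Define a dg category $\CB$ whose objects are symbols $U\boxtimes M$, where $U$ is a bounded complex of graded projective $\Lambda(g)$-modules and $M\in\Db(X)$. Its morphisms are
$$\CB(U\boxtimes M,U'\boxtimes M')=\bigoplus_{\gamma\in\Gamma}\Hom^\bullet(U,U')_\gamma\otimes\Hom^\bullet(\gamma M,M').$$
Composition is given, with the usual sign rule, by $(u'\otimes\varphi')(u\otimes\varphi)=\pm u'u\otimes\varphi'\gamma'(\varphi)$, where $\gamma'\in\Gamma$ is the degree of $u'$.

In the perfect derived category of $\CB$, the operation $\boxtimes$ preserves cones and summands in each variable, and $(\gamma U)\boxtimes(\gamma M)\cong U\boxtimes M$. So if $U_1,\ldots,U_n$ generate the graded perfect complexes up to shift, and each $T_i$ generates $\Db(X)$, then $\bigoplus U_i\boxtimes T_i$ is a generator.

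Take first $U_i=P_i$, with any bundles $T_i$ admissible for $g$. By the K\"unneth formula this generator has no self-extensions, and its endomorphism algebra is $A(g)$. Now take the complexes of Lemma \ref{mut}, with bundles admissible for $g'$. In the same way we get a generator without self-extensions whose endomorphism algebra is $A(g')$. The result follows from Subsection \ref{equivs}.
\end{proof}

\begin{rmk}
The trivial extension of $\Lambda$ is the Brauer graph algebra of a graph with two vertices and $n$ edges, and $U$ induces a tilting mutation which returns to this algebra. Thus, when $X$ is a point, our moves close up like the circles of equivalences in \cite{grant}. With coefficients in $X$ the tuple $g$ records the path that has been taken.
\end{rmk}

\section{Transporting gradings}

We show that gradings by free groups pass through stable equivalences of Morita type between algebras such as ours. In this section and the next, $k$ is algebraically closed.

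\subsection{Rigid modules}

A module $M$ is \emph{rigid} if $\Ext^1(M,M)=0$.

\begin{lem}\label{gradable}
If $B$ is graded by a free group $\pi$, then every rigid $B$-module $M$ admits a grading.
\end{lem}
\begin{proof}
\textit{Step 1:}
We recall the standard argument for $\pi=\Z$. The group $k^\times$ acts on $B$, giving twisted modules $M^t$. A rigid module has an open orbit in its module variety, so $M^t\cong M$ for $t$ in an open subgroup of $k^\times$, that is, for all $t$. Hence the linear algebraic group of pairs $(t,\varphi:M\xrightarrow{\sim}M^t)$ maps onto $k^\times$, and it has a one-parameter subgroup lying over $t\mapsto t^l$ for some $l>0$. Dividing its weights on $M$ by $l$ gives a $\Q$-grading of $M$, and taking integer parts gives a $\Z$-grading.

\textit{Step 2:}
In general we may assume that $M$ is indecomposable. For a right $\pi$-set $\Sigma$, a \emph{$\Sigma$-grading} is a decomposition $M=\bigoplus_{\sigma\in\Sigma}M_\sigma$ with $M_\sigma B_\gamma\subset M_{\sigma\gamma}$. There is always one, with $\Sigma$ a point. Given such a grading, let $\Theta$ be the finite graph whose vertices are the $\sigma$ with $M_\sigma\neq0$, and which has an edge $\sigma\to\sigma\gamma$, labelled $\gamma$, whenever both ends are vertices and $B_\gamma\neq0$. It is connected because $M$ is indecomposable.

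Choose $\Sigma$ and the grading so that $\Theta$ has as many vertices as possible and, subject to this, as few edges as possible. Fix a vertex $\sigma_0$, and let $K\leq\pi$ consist of the labels of closed walks at $\sigma_0$. Here edges may be traversed backwards, with the inverse label. For each vertex $\sigma$, let $c_\sigma$ be the label of some walk from $\sigma_0$ to $\sigma$. If $K=1$, then placing $M_\sigma$ in degree $c_\sigma$ gives the required grading.

\textit{Step 3:}
Suppose that $K\neq1$. Choose a surjection $\phi:K\to\Z$ and an element $\kappa$ with $\phi(\kappa)=1$. Give the edge $\sigma\to\sigma\gamma$ the weight $\phi(c_\sigma\gamma c_{\sigma\gamma}^{-1})$. The $\Sigma$-graded modules supported on $\Theta$ are the modules over a finite-dimensional algebra $\bar B$. It is spanned by a copy of $B_\gamma$ for each edge labelled $\gamma$, modulo the products which pass through a point of $\Sigma$ outside $\Theta$. The weights define a $\Z$-grading on $\bar B$.

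The module $M$ is rigid over $\bar B$, because the degree-preserving part of a $B$-linear splitting is again a $B$-linear splitting. By Step 1 it has a $\Z$-grading $M_\sigma=\bigoplus_d M_{\sigma,d}$. Placing $M_{\sigma,d}$ in degree $(\ker\phi)\kappa^dc_\sigma$ gives a grading by the $\pi$-set $\ker\phi\backslash\pi$, and distinct pairs $(\sigma,d)$ give distinct cosets.

By the maximality of the number of vertices, each $M_\sigma$ lies in a single degree $d_\sigma$. So the new graph is a subgraph of $\Theta$, and by the minimality of the number of edges it is all of $\Theta$. This means that each edge $\sigma\to\sigma\gamma$ has weight $d_{\sigma\gamma}-d_\sigma$. Then $\phi$ vanishes on $K$, which is a contradiction.
\end{proof}

\subsection{Stable equivalences}

We use two results from Rickard and Rouquier's work on reconstruction, where an approach through $A_\infty$-algebras is also suggested.
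\begin{enumerate}
\item Suppose that a triangulated category is generated by objects $S_p$ with $\Hom(S_p,S_q)=k^{\delta_{pq}}$ and $\Hom(S_p,S_q[j])=0$ for $j<0$. Then their iterated extensions form the heart of a bounded $t$-structure. It has finite length, and its simple objects are the $S_p$ \cite[\S3.2]{rr}.
\item Suppose that $B$, $B'$ and $B''$ are self-injective without simple projective modules, and that two exact functors induce stable equivalences from $B'$ and from $B''$ to $B$. If the two sets of images of simple modules agree up to stable isomorphism, then $B'$ and $B''$ are Morita equivalent \cite[\S4.1]{rr}. This is a consequence of a theorem of Linckelmann \cite{lin}.
\end{enumerate}

\begin{prop}\label{transport}
Let $B$ and $B'$ be basic self-injective algebras without simple projective modules which are stably equivalent of Morita type. Suppose that $B$ is graded by a free group $\pi$ and that each simple $B'$-module is rigid. Then $B'$ has a $\pi$-grading for which there is a graded stable equivalence between $B'$ and $B$. Any given complete set of primitive orthogonal idempotents of $B'$ can be taken to have trivial degree.
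\end{prop}
\begin{proof}
\textit{Step 1:}
Let $X_p$ be the indecomposable $B$-modules which correspond to the simple $B'$-modules. They are rigid, so by Lemma \ref{gradable} we may grade them. Let $Q$ be the sum of graded projective resolutions of the $X_p$, and let $\CE=\bigoplus_\gamma\Hom^\bullet_B(Q,Q)_\gamma$. This is a $\pi$-graded dg algebra with idempotents $f_p$.

Define a graded dg subalgebra $E$ as follows. Put $E^j=0$ for $j<0$ and $E^0=\bigoplus kf_p$. Let $E^1$ be a graded $E^0$-bimodule complement to the coboundaries in $\CE^1$, and put $E^j=\CE^j$ for $j\geq2$. Then $H^j(f_qEf_p)=\Ext^j_B(X_p,X_q)$ for $j\geq1$.

By the first result above, the iterated extensions of the dg modules $S_p=f_pE$ form an abelian category $\CH$ of finite length. The functor $\Phi=-\otimes^{\mathbf L}_EQ$ sends $S_p$ to $X_p$, so it gives an exact functor from $\CH$ to $B$-modules. For $M,M'\in\CH$, the induced map
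\begin{equation}\label{compare}
\Hom(M,M'[j])\to\underline{\Hom}_B(\Phi M,\Omega^{-j}\Phi M')
\end{equation}
is surjective for $j=0$ and bijective for $j\geq1$. This holds for simple objects by construction, and in general by the five lemma and induction on length.

\textit{Step 2:}
Every object of the stable category of $B$ is an iterated extension of the $X_p$, so by (\ref{compare}) it is in the essential image of $\Phi$. Choose $M$ with $\Phi M$ stably isomorphic to $\Omega X_p$. By (\ref{compare}) there is an extension $0\to M\to P\to S_p\to0$ for which $\Phi P$ is projective. Using (\ref{compare}) again, $P$ is both projective and injective in $\CH$.

Hence $\CH$ is the module category of a basic self-injective algebra $B''$, namely the endomorphism algebra of the sum $P''$ of the projective covers of the $S_p$. As $\Phi P''$ is projective, no $S_p$ is projective, and $\Phi$ induces a triangle functor of stable categories. This functor is essentially surjective and bijective on $\Ext^1$, so it is an equivalence. By the second result above, $B''\cong B'$.

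\textit{Step 3:}
We claim that $P''$ is represented by a $\pi$-graded dg module, built from shifts of the $S_p$. Suppose that $M\in\CH$ is so represented and has simple top $S_p$. If $M$ is not projective, then some $\Ext^1(M,S_q)$ contains a nonzero homogeneous class. The corresponding extension is graded, has top $S_p$, and is longer than $M$. Starting from $S_p$, this process must stop at its projective cover, which proves the claim.

Therefore $B''$ is graded, with a complete set of primitive orthogonal idempotents of trivial degree, and $\Phi P''$ is a graded bimodule which is projective on each side. The adjoint functors $-\otimes_{B''}\Phi P''$ and $\Hom_B(\Phi P'',-)$ act on the graded stable categories and commute with shifts. The cones of the unit and counit are projective once the grading is forgotten, so they are projective. This gives the graded stable equivalence. Finally, any two complete sets of primitive orthogonal idempotents of $B'$ are conjugate.
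\end{proof}

\begin{rmk}
For a derived equivalence there is a shortcut. A tilting complex is a rigid module over the algebra whose modules are the complexes in a fixed range of degrees. So Lemma \ref{gradable} grades the complex, and hence its endomorphism algebra.
\end{rmk}

\section{Recovering the monodromy}

Let $\pi$ be the free group on $t_2,\ldots,t_n$, and put $t_1=1$. We show that $B(g)$ has essentially one connected $\pi$-grading, and that the resulting module $N(B(g))$ determines $H(g)$.

\subsection{The standard grading}

The \emph{standard grading} of $A(g)$ places $A_{ii}$ and $A^a_{ji}$ in trivial degree, and $A^b_{ji}$ in degree $t_jt_i^{-1}$. We extend it to $B(g)$ by giving the dual of each homogeneous component the inverse degree.

\begin{prop}\label{unique}
Suppose that $B=B(g)$ has a connected $\pi$-grading in which the idempotents $e_p$ have trivial degree. After regrading, it is the image of the standard grading under an automorphism of $\pi$.
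\end{prop}
\begin{proof}
As $e_qBe_p=e_qAe_p$ for $p<q$, the subalgebras $A=A(g)$ and $A_{ii}$ are graded.

\textit{Step 1:}
Fix $i$. Since $A_{ii}\cong R$ is connected, we can join its vertices by a tree of nonzero homogeneous elements, and regrade so that these have trivial degree. Let $K$ be generated by the degrees which now occur in $A_{ii}$. If $K\neq1$, choose a surjection $\phi:K\to\Z$. Multiplying each homogeneous element $u$ by $\phi(\deg u)$ defines a derivation, which is nonzero in any characteristic because $\phi$ is onto.

By Lemma \ref{tilt} this derivation is inner. It kills the idempotents, so it is the commutator with an element $\sum\alpha_pe_p$, where $\alpha_p\in k$. It kills the tree, so the $\alpha_p$ are all equal and the derivation is zero. This contradiction shows that we may assume that every $A_{ii}$ has trivial degree.

\textit{Step 2:}
The homogeneous components of $A_{i+1,i}$ are now bimodule summands. By Subsection \ref{constr} and the Krull--Schmidt theorem, there are at most two of them. Let $p$ and $q$ have levels $i$ and $i+1$, and call an element of $e_qAe_p$ \emph{pure} if it has type $a$ or type $b$.

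Suppose that $i+1<n$, and take a vertex $q'$ of level $i+2$. A composite of nonzero maps between line bundles on $X$ is nonzero. So, by admissibility, $u\in e_qAe_p$ is pure if and only if $vu=0$ for some nonzero $v\in e_{q'}Ae_q$. Choose a two-sided invariant order on $\pi$. Taking highest and lowest terms in $vu=0$ shows that the homogeneous components of a pure element, of which there are at most two, are pure. They must then have the same type as their sum. If $i+1=n$ we argue in the same way, multiplying on the other side by elements from level $i-1$.

Thus $A^a_{i+1,i}$ and $A^b_{i+1,i}$ are graded bimodules. Being indecomposable, each lies in a single degree. By regrading whole levels we can give every $A^a_{i+1,i}$ trivial degree. Define $y_i\in\pi$ so that $y_1=1$ and $A^b_{i+1,i}$ has degree $y_{i+1}y_i^{-1}$. By the product formulas of Subsection \ref{constr}, $A^a_{ji}$ has trivial degree and $A^b_{ji}$ has degree $y_jy_i^{-1}$ for all $i<j$.

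\textit{Step 3:}
The algebra $e_pBe_p$ has basis $e_p,s_p$, where $s_p\in DA$ is dual to $e_p$. A homogeneous element of nontrivial degree is nilpotent, so $s_p$ is homogeneous, of degree $z_p$ say. Let $p<q$ and let $u\in e_qAe_p$ be nonzero of degree $\gamma$. There is a homogeneous $u'\in e_pBe_q=D(e_qAe_p)$ with $u'u=s_p$, and then $uu'=s_q$. Hence $z_q=\gamma z_p\gamma^{-1}$.

Any two vertices are linked by a chain of elements of trivial degree, so all the $z_p$ are equal to one element $z$, and this commutes with every $y_i$. The dual of the degree $\gamma$ part of $A$ has degree $z\gamma^{-1}$. As the grading is connected, $z$ and the $y_i$ generate $\pi$. So $z$ is central, and hence trivial. The endomorphism $t_i\mapsto y_i$ of $\pi$ is therefore surjective, and it is the required automorphism.
\end{proof}

\subsection{The stable Grothendieck group}

Give $B=B(g)$ its standard grading. Define $\rho:\pi\to\Gamma$ by $\rho(t_i)=g_ig_1^{-1}$, so that the image of $\rho$ is $H(g)$. Through $\rho$, the group $\pi$ acts on $V=K_0(X)\otimes\Q$, preserving the nondegenerate Euler form $\chi$. Let $\omega$ be multiplication by the canonical bundle on $V$. It is unipotent and commutes with $\pi$. Since $X$ has even dimension, Serre duality gives $\chi(v,u)=\chi(u,\omega v)$.

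Let $\BT$ be the graph with two copies of $\pi$ as its vertices, and with an edge $(\gamma,i)$ from $\gamma$ in the first copy to $\gamma t_i$ in the second, for $1\leq i\leq n$. It is the universal cover of the graph with two vertices joined by $n$ edges, so it is a tree. Write $C_0$ and $C_1$ for the rational vector spaces spanned by its vertices and edges, $\partial:C_1\to C_0$ for the boundary map, and $\partial^*:C_0\to C_1$ for its transpose. Both maps are injective.

For edges $\varepsilon=(\gamma,i)$ and $\varepsilon'=(\gamma',j)$, put $c(\varepsilon,\varepsilon')=1$ if they are equal, or if they share a vertex and $i<j$. Otherwise put $c(\varepsilon,\varepsilon')=0$. As operators on $C_1$ we have
$$c+c^*=\partial^*\partial.$$

\begin{lem}\label{cartan}
The standard grading is connected, and $N(B)$ is the cokernel of the endomorphism $c\otimes1+c^*\otimes\omega$ of $C_1\otimes V$, where $\pi$ acts diagonally.
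\end{lem}
\begin{proof}
To the graded projective module $\gamma e_{(i,L)}B$ we attach the edge $\varepsilon=(\gamma,i)$ and the class $u=[\rho(\gamma)L]$. This identifies the rational Grothendieck group of graded projective modules with the $\Q\pi$-module $C_1\otimes V$.

Consider a second module $\gamma'e_{(j,L')}B$, with edge $\varepsilon'$ and class $v$. The maps of trivial degree from the first to the second are the elements of $e_{(j,L')}Be_{(i,L)}$ of degree $\gamma'^{-1}\gamma$. For $i<j$, type $a$ contributes when $\gamma=\gamma'$ and type $b$ contributes when $\gamma t_i=\gamma't_j$. In both cases the contribution is isomorphic to $\Hom(\rho(\gamma)L,\rho(\gamma')L')$, which has dimension $\chi(u,v)$. Including the spaces $A_{ii}$ and $DA$, we see that in general the dimension is
$$c(\varepsilon,\varepsilon')\chi(u,v)+c(\varepsilon',\varepsilon)\chi(v,u).$$
The graded simple modules form the basis dual to the indecomposable graded projectives. Identifying $V$ with its dual by $v\mapsto\chi(-,v)$, we obtain the stated formula for the Cartan map.

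As $R$ and $\BT$ are connected and the bundles are admissible, any two graded simple modules are linked by a chain of nonsplit extensions. They are indecomposable objects which generate the graded stable category, so the grading is connected.
\end{proof}

\begin{lem}\label{ends}
Let $N_0=C_1/\partial^*\partial C_1$, and let $U$ be a finite-dimensional $\Q\pi$-module. Then $N_0\otimes U$ has a largest finite-dimensional submodule, and this is isomorphic to $U$.
\end{lem}
\begin{proof}
Since $C_0/\partial C_1=\Q$, there is an exact sequence
$$0\to\Q\to N_0\to C_1/\partial^*C_0\to0.$$
The last term is the compactly supported cohomology $H^1_c(\BT,\Q)$, which is the space of locally constant functions on the ends of $\BT$, modulo constants. We claim that it has no nonzero finite-dimensional submodule. Such a submodule lifts to a finite-dimensional invariant space of functions, whose common level sets form a finite invariant partition of the ends into open and closed subsets. A subgroup of finite index in $\pi$ preserves each part. But such a subgroup has dense orbits on the ends, as $\pi$ is free of rank at least $2$. So all the functions are constant, which proves the claim.

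A finite-dimensional submodule $U'$ of $H^1_c(\BT,\Q)\otimes U$ gives a map from $U'\otimes U^*$ to $H^1_c(\BT,\Q)$. This is zero by the claim, so $U'=0$. The lemma follows on tensoring the exact sequence with $U$.
\end{proof}

For a $\Q\pi$-module $N$, let $K(N)$ be the normal subgroup of $\pi$ consisting of the elements which act trivially on every composition factor of every finite-dimensional submodule of $N$.

\begin{prop}\label{recover}
If $H(g)$ has no nontrivial nilpotent normal subgroup, then $K(N(B))=\ker\rho$. Hence $\pi/K(N(B))\cong H(g)$.
\end{prop}
\begin{proof}
Filter $V$ by the submodules $V_l=\ker(\omega-1)^l$. The map of Lemma \ref{cartan} preserves the filtration $C_1\otimes V_l$, and on each quotient it induces the injective map $\partial^*\partial\otimes1$. So $N(B)$ has a filtration with quotients $N_0\otimes(V_l/V_{l-1})$. By Lemma \ref{ends}, every composition factor of a finite-dimensional submodule of $N(B)$ is a composition factor of $V$. Hence $\ker\rho\subset K(N(B))$.

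The first term of the filtration shows that $V_1$ embeds in $N(B)$. As $r_i\cdot K_Z=0$, the classes on $Z$ whose Chern character lies in $W$ are fixed by the canonical bundle. Their external products form a copy of $W\otimes W$ in $V_1$, so $\Gamma$ acts faithfully on $V_1$. The normal subgroup $\rho(K(N(B)))$ of $H(g)$ acts trivially on the composition factors of $V_1$. It is therefore nilpotent, and so trivial.
\end{proof}

\begin{thm}\label{monodromy}
Let $g,g'\in\Gamma^n$, and suppose that $H(g)$ and $H(g')$ have no nontrivial nilpotent normal subgroups. If $B(g)$ and $B(g')$ are stably equivalent of Morita type, then $H(g)\cong H(g')$. This remains true if the two algebras are built from different choices of $\lambda$ and $J$.
\end{thm}
\begin{proof}
Neither algebra has a simple projective module. The radical of $e_pB(g')e_p$ is spanned by $s_p$, which is a product of two radical elements of $B(g')$, so the simple $B(g')$-modules are rigid.

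Give $B(g)$ its standard grading and transport it to $B(g')$ by Proposition \ref{transport}. The new grading is connected by Lemma \ref{cartan}. So by Proposition \ref{unique}, the modules $N(B(g))$ and $N(B(g'))$ for the standard gradings differ by an automorphism of $\pi$. Now apply Proposition \ref{recover}.
\end{proof}

\section{Undecidability}

It remains to find tuples for which the two halves of Theorem B meet.

\subsection{Redundant tuples}

Given a list $h=(h_1,\ldots,h_s)$ of elements of $\Gamma$, let $\hat h$ be the list consisting of $1$, all the $h_i$, and all the products $h_ih_j$, in a fixed order. Form a tuple $g(h)$ by writing down $\hat h$ twice and then replacing each entry $x$ with the adjacent pair $x,x$. Its monodromy group is generated by $h$.

\begin{lem}\label{redundant}
Suppose that $h$ and $h'$ are lists of the same length which both generate $\Gamma$, and that $h_i^{-1}h'_i\in[\Gamma,\Gamma]$ for all $i$. Then $g(h)$ and $g(h')$ are related by braid moves and their inverses.
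\end{lem}
\begin{proof}
Write $y*x=yx^{-1}y$, so that $y*(y*x)=x$. We have sequences of moves
\begin{gather*}
(y,x,x)\mapsto(x,x*y,x)\mapsto(x,x,y),\\
(x,x,y)\mapsto(x,y,y*x)\mapsto(y,y*x,y*x).
\end{gather*}
So an adjacent pair $x,x$ can be moved freely, and can be replaced by $y*x,y*x$ for any other entry $y$, without changing the rest of the tuple.

Suppose that the other entries include $\hat h$. Then we can apply to our pair any element of the group generated by the permutations $\psi_y(x)=y*(1*x)=yxy$, for $y$ in $\hat h$. The permutation $\psi_{h_ih_j}^{-1}\psi_{h_i}\psi_{h_j}$ is right multiplication by $h_jh_ih_j^{-1}h_i^{-1}$. Conjugating right multiplication by $u$ with $\psi_{h_i}^{\pm1}$ gives right multiplication by the conjugates of $u$ by $h_i^{\pm1}$. As $h$ generates $\Gamma$, we can therefore multiply our pair by any element of $[\Gamma,\Gamma]$.

Use the first copy of $\hat h$ to change the second into $\hat h'$, one pair at a time. Then use this copy of $\hat h'$ to change the first.
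\end{proof}

\subsection{Proof of the main theorem}\label{pfa}

\begin{proof}[Proof of Theorem A]
Let $k_0$ be the prime field of $k$, and choose $m$, $\lambda$ and $J$ over a finite extension $k_1$ of $k_0$. Let $F$ be the free group on the generators of the groups $G_w$ of Theorem \ref{rabin}, and let it act on $Z$ by Lemma \ref{auts}. Let $h^w$ be Mihailova's list of generators of $H_w$, and put $g^w=g(h^w)$. The length $n$ of $g^w$ is independent of $w$, and $H(g^w)=H_w$.

The variety $X$ and the generators of $\Gamma$ are fixed and given by explicit equations over $k_1$. Cohomology of coherent sheaves on $X$, and composition of maps between them, can be computed by Gr\"obner basis methods. So we can find admissible bundles for $g^w$ by searching through the integers $d_1,\ldots,d_n$, and then compute structure constants for $A(g^w)$. We regard this $k_1$-algebra as a $k_0$-algebra, and put
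$$A_w=A(g^w)\otimes_{k_0}k.$$
As $k_1/k_0$ is separable, $A_w$ has finite global dimension and its trivial extension is $B_w=B(g^w)\otimes_{k_0}k$.

If $w=1$ in $G$, then $h^w$ and $h^1$ both generate $\Gamma$, and they agree modulo commutators. So (1) implies (2) by Lemma \ref{redundant} and Theorem \ref{braid}. By Subsection \ref{equivs}, (2) implies (3) and (3) implies (4).

Assume (4), and extend scalars to an algebraic closure of $k$. Then $B_w$ becomes a product of algebras $B(g^w)$, one for each embedding of $k_1$, built from the conjugates of $\lambda$ and $J$. The same holds for $B_1$. These blocks are not semisimple, so their stable categories are indecomposable, and the equivalence restricts to a stable equivalence of Morita type between a block on each side. By Lemma \ref{mih} we may apply Theorem \ref{monodromy}, which gives $H_w\cong H_1=F\times F$. Using Lemma \ref{mih} again, $w=1$ in $G$.

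Finitely presented groups with unsolvable word problem exist by the Novikov--Boone theorem (see \cite{miller}), and this gives the final statement.
\end{proof}

\begin{rmk}
The number of simple modules of $A_w$ does not depend on $w$. If the characteristic is not $2$ or $3$ we can take $k_1=k_0$ and $m=2$. Then the collection on $Z$ has $18$ members, and $A_w$ is given by an acyclic quiver with relations on $324n$ vertices.
\end{rmk}

\subsection{Invariants and bounds}

Fix a group $G$ with unsolvable word problem.

\begin{cor}
Let $I_1,I_2,\ldots$ be integer-valued derived invariants of symmetric $k$-algebras, such that $I_j(B)$ can be computed from $j$ and structure constants for $B$ in the prime field. Then there is a word $w$ with $I_j(B_w)=I_j(B_1)$ for all $j$, although $B_w$ and $B_1$ are not even stably equivalent of Morita type.
\end{cor}
\begin{proof}
Otherwise we could solve the word problem by searching simultaneously for a proof that $w=1$ and for an index $j$ with $I_j(B_w)\neq I_j(B_1)$.
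\end{proof}

\begin{cor}
Let $k$ be finite. There is no computable function $\beta$ such that every algebra $B$ derived equivalent to $B_1$ is related to it by a two-sided tilting complex whose terms have total dimension at most $\beta(\dim B)$.
\end{cor}
\begin{proof}
Suppose that $\beta$ exists, and take $B=B_w$. The algebra $B_1$ has a fixed number of blocks. Shifting the summands of a two-sided tilting complex block by block, and discarding acyclic summands, we can also bound the degrees in which it is nonzero in terms of $\beta(\dim B_w)$. This leaves finitely many complexes of bimodules to test.

Such a complex is a two-sided tilting complex if and only if it is perfect on each side and each algebra maps isomorphically to its derived endomorphism algebra over the other \cite{rictwo}. Over a self-injective algebra, a complex is perfect if and only if a syzygy of its projective resolution, taken below the range of the complex, is projective. So both conditions can be checked by linear algebra. We could then decide condition (3) of Theorem A, which is impossible.
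\end{proof}

\end{document}
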